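\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\EX}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CLE}{\mathrm{CLE}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Level loops of the Gaussian free field on Riemann surfaces and the Selberg zeta function}
\author{Claude}
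\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the law of the isotopy class of the non-contractible level loops of the Gaussian free field (nested $\CLE_4$) on an arbitrary compact Riemann surface with boundary. Its generating function is an average of the Selberg zeta function at $s=1/2$, twisted by a flat bundle of rank two. In conformal field theory, this function arises from sewing degenerate conformal blocks of central charge $c=1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article has an analytic part and a probabilistic part. In the first, we expand a twisted Dirac determinant in the basis of multicurves and control the coefficients as the surface degenerates. In the second, we construct the level loops of the Gaussian free field (GFF) on a Riemann surface and prove that these coefficients give their probabilities. The problem comes both from conformal field theory (CFT) and from random geometry.

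\smallskip

Lafay, Peltola \& Roussillon~\cite{LPR24} used fused Specht polynomials to construct the genus zero \emph{conformal blocks} with $c=1$ and degenerate weights $k^2/4$, expecting them to describe the GFF. For level lines attached to the boundary of a simply connected domain, this was confirmed by Karrila, Peltola \& Schoug~\cite{KPS26}, following~\cite{PeW19,LW21}. Huang, Liu \& Wu~\cite{HLW26} found the probability that all such lines cross an annulus. CFT predicts more. Sewing these blocks produces blocks of every genus, which should describe the field on every surface, including its closed loops.

In a disc, the closed level loops form the nested \emph{conformal loop ensemble} $\CLE_4$~\cite{SW12,ASW19}. Kenyon~\cite{Ken14} introduced flat $\SL_2$ connections to study the topology of such loops. For a disc with punctures, Dub\'edat~\cite{Dub19} identified the resulting observable with an isomonodromic tau-function, and it determines the law by~\cite{BC21,BW23}. The law in an annulus was predicted by Cardy~\cite{Car06} and is now known~\cite{ALS22,ARS22}. We know of no published exact law on any other bordered surface, even the pair of pants or the one-holed torus. Both usual tools fail there: without marked points there is no BPZ equation, and Gaussian partition functions only detect homology classes.

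\smallskip

\textbf{Short description of our results.}
Let $\Sigma$ be a compact connected Riemann surface with non-empty boundary, other than the disc. Its interior is the quotient of the upper half-plane by a free Fuchsian group $\pi_1(\Sigma)$, which we lift to $\SL_2(\mathbb R)$. For a representation $V$ of this group, the twisted Selberg zeta function is
\begin{equation}\label{eq:selberg}
\zeta(s,V)=\prod_{\gamma}\prod_{k\ge0}\det\big(1-\sgn(\tr\gamma)\,V(\gamma)\,e^{-(s+k)\ell(\gamma)}\big).
\end{equation}
Here $\gamma$ runs over the primitive conjugacy classes and $\ell$ is hyperbolic length. The product converges for large $\operatorname{Re}s$ and extends to an entire function. We set $Z(V)=\zeta(1/2,V)$.

Take the GFF on $\Sigma$ with zero boundary values, normalized so that a level loop separates two consecutive integer heights. In Section~\ref{sec:loops} we construct these loops by exploring the field from the boundary, until the unexplored part contains no non-contractible curve of bounded length. Let $\mathbf\Gamma$ be the isotopy class of the collection of non-contractible loops found. For a multicurve $\Gamma$, let $N(\Gamma)$ be the number of ways to assign integers to its complementary regions, with zero along $\partial\Sigma$ and a change of $\pm1$ across each loop.

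\begin{theorem}\label{thm:main}
The collection $\mathbf\Gamma$ is almost surely finite. For every $\rho\colon\pi_1(\Sigma)\to\SL_2(\bC)$,
\begin{equation}\label{eq:main}
\EX\bigg[\frac1{N(\mathbf\Gamma)}\prod_{\gamma\in\mathbf\Gamma}\tr\rho(\gamma)\bigg]
=\frac{\int Z(\rho\otimes\chi)\,d\chi}{\big(\int Z(\chi)\,d\chi\big)^2},
\end{equation}
where $d\chi$ is the Haar probability measure on the unitary characters of $\pi_1(\Sigma)$. This identity determines the law of $\mathbf\Gamma$. Indeed, the right-hand side has a unique rapid expansion $\sum_\Gamma c_\Gamma\prod_{\gamma\in\Gamma}\tr\rho(\gamma)$ in the sense of Section~\ref{subsec:multi}, and
\[
\PR[\mathbf\Gamma=\Gamma]=N(\Gamma)\,c_\Gamma .
\]
\end{theorem}

In particular, all the coefficients $c_\Gamma$ are non-negative, and the law of $\mathbf\Gamma$ does not depend on the exploration. Theorem~\ref{thm:general} allows any integer boundary value on each boundary circle. Examples~\ref{ex:annulus} and~\ref{ex:torus} treat the annulus and the one-holed torus. We do not treat closed surfaces, and we do not prove that the loops, as sets, are independent of the exploration.

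The proof shows that the coefficients are martingales for the exploration. Since we do not know beforehand that they are positive, the main difficulty is to bound them. The multicurve basis does not depend on a marking of the surface, so this can be done by compactness in moduli space (Proposition~\ref{prop:bound}). The same compactness shows that level loops close up in every genus (Lemma~\ref{lem:close}). For planar domains, that fact is due to Aru, Lupu \& Sep\'ulveda~\cite{ALS20}.

Several ingredients are borrowed. The expansion in multicurves follows~\cite{FG06,BC21}. The sewing of Szeg\H o kernels is standard; see~\cite{TZ11}. The exponential martingales are of the kind used in~\cite{Dub09,KM13}, and the energy argument in Section~\ref{subsec:proof} adapts an idea of~\cite{ALS20}.

\section{Twisted determinants and their multicurve expansions}\label{sec:det}

A \emph{surface} is a compact Riemann surface $\Sigma$ each of whose components has boundary. We orient $\partial\Sigma$ with $\Sigma$ on its left, and write $X$ for the Schottky double. \emph{Boundary data} is a function $u\colon\partial\Sigma\to\bZ$ that either is locally constant, or has exactly two jumps: by $+1$ at a point $x$ and by $-1$ at a point $y$. These \emph{marked points} will appear while a loop is being traced.

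\subsection{Multicurves}\label{subsec:multi}

A \emph{multicurve} is the isotopy class of a finite disjoint union of non-contractible simple loops, together with one simple arc from $x$ to $y$ if there are marked points.

Fix disjoint crosscuts $e$, called \emph{cuts}, which avoid the marked points and divide $\Sigma$ into discs. Choose a direction of crossing for each. The \emph{flux} $m_e$ is the value of $u$ at the right end of $e$ minus its value at the left end. A \emph{configuration} is an oriented multicurve whose algebraic crossing number with each $e$ is $m_e$, the arc being oriented from $x$ to $y$. Equivalently, it is the jump set of an integer function that extends $u$ and increases by one from the left to the right of each curve. All configurations define the same $1$-chain $c_u$ up to homology. Let $N_u(\Gamma)$ be the number of configurations with underlying multicurve $\Gamma$, so that $N_0=N$.

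A flat $\SL_2(\bC)$ bundle $\rho$ is given by its transports $\rho_e$ across the cuts, up to a gauge transformation in each disc. With vectors $v_x,v_y$ in the fibres over the marked points, set
\[
W_\Gamma=\det\big(\rho(\text{arc})v_x,v_y\big)\prod_{\text{loops }\gamma}\tr\rho(\gamma).
\]
The first factor is omitted if there is no arc. An \emph{invariant function} is a gauge invariant holomorphic function $f$ of the $\rho_e$, linear in each of $v_x,v_y$. Let $\|f\|$ be its supremum over unitary $\rho_e$ and unit vectors.

Let $v_+,v_-$ be the standard basis of $\bC^2$. To define $\ct_u f$, put $\rho_e=\diag(t_e,t_e^{-1})$, $v_x=v_+$ and $v_y=v_-$, and take the coefficient of $\prod t_e^{m_e}$. Each trace then becomes a sum over two orientations, so
\begin{equation}\label{eq:ct}
\ct_uW_\Gamma=N_u(\Gamma).
\end{equation}

Let $|\Gamma|$ be the least number of crossings of $\Gamma$ with the cuts. A series $\sum c_\Gamma W_\Gamma$ is \emph{rapid} if $\sum|c_\Gamma|\,|\Gamma|^{K|\Gamma|}<\infty$ for every $K$. This notion does not depend on the cuts.

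\begin{lemma}\label{lem:expand}
Let $f$ be an invariant polynomial of degree at most $d_e$ in each $\rho_e$, and let $M=2+\sum d_e$. Then $f$ is a unique linear combination $\sum c_\Gamma W_\Gamma$. Every $\Gamma$ that occurs can be drawn with at most $d_e$ crossings of each $e$, and
\[
\sum|c_\Gamma|\le M^{CM}\|f\|,
\]
where $C$ depends only on the number of cuts. Moreover, the sum of a rapid series determines its coefficients.
\end{lemma}

\begin{proof}
Draw $\Gamma$ with the least number of crossings. In each disc it is then a non-crossing pairing in which no chord joins a side to itself. The Peter--Weyl component of $W_\Gamma$ of highest spin is obtained by symmetrizing the strands on each side. These symmetrized pairings are the standard basis of the $\SL_2$-invariants in a tensor product of symmetric powers. By triangularity, the $W_\Gamma$ are linearly independent.

By the Peter--Weyl theorem, $f$ is a combination of monomials in the matrix and vector entries, with coefficients of total absolute value at most $C^M\|f\|$. Average each monomial over $\mathrm{SU}(2)$ in every disc. In a given disc, the monomial defines a tensor product of vectors $v_\pm$. Its average vanishes unless each sign occurs the same number $r$ of times. In that case the average is $1/(r+1)$ times the mean of the $r!$ products of determinants that pair opposite signs.

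Orient every chord from the smaller index to the larger. The Pl\"ucker relation $[13][24]=[12][34]+[14][23]$ writes any pairing as a non-negative combination of non-crossing ones. Evaluating at the vectors $(1,i)$, $i\le2r$, shows that the coefficients sum to at most $(2r)^r$. Gluing non-crossing pairings along the cuts gives $\pm2^kW_\Gamma$, where $k\le M$ counts the contractible loops. This proves the bound.

Finally, suppose that a rapid series sums to zero. Its partial sum over $|\Gamma|\le n$ has norm $o(n^{-Kn})$ for every $K$. By the bound just proved, every coefficient vanishes.
\end{proof}

\subsection{Sewing and the Dirac determinant}

A \emph{presentation} of $\Sigma$ consists of the following data.
\begin{itemize}
\item Finitely many Riemann spheres, called \emph{pieces}.
\item Disjoint closed discs $D_a$ in the pieces, symmetric about the real axis and avoiding the marked points.
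\item Conformal coordinates $\zeta_a$ near $D_a$, real and increasing on the real axis, which map $D_a$ onto the unit disc.
\item A pairing $e=\{a,\bar a\}$ of the discs, with numbers $q_e\in(0,1]$.
\end{itemize}
We require that removing the sets $|\zeta_a|<\sqrt{q_e}$ and gluing by $\zeta_a\zeta_{\bar a}=-q_e$ produces $X$, with the upper half-planes producing $\Sigma$. The seams are the doubles of cuts. Any analytic cuts orthogonal to $\partial\Sigma$ give a presentation with $q_e=1$, by capping off with discs.

Let $V$ be a flat vector bundle on $\Sigma$, pulled back to $X$, with transport $V_a=V_{\bar a}^{-1}$ from side $a$ to side $\bar a$. Expand a $V$-valued half-differential as
\[
\sum_{k\ge0}\big(r_{a,k}\zeta_a^k+p_{a,k}\zeta_a^{-k-1}\big)\sqrt{d\zeta_a}.
\]
We call $(a,k)$ a \emph{mode}. The gluing condition is $p=\sR r$, where
\begin{equation}\label{eq:R}
p_{\bar a,k}=\varepsilon_a(-1)^kq_e^{k+1/2}\,V_a\,r_{a,k}.
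\end{equation}
The signs $\varepsilon_a=-\varepsilon_{\bar a}$ fix a spin structure.

Let $\sS^0(z,w)=\sqrt{dz\,dw}/(z-w)$ if $z,w$ lie in the same piece, and $\sS^0=0$ otherwise. Its Taylor coefficients at the centres of the discs, in $w$, in $z$ and in both variables, define a row $\mathsf f(z)$, a column $\mathsf b(w)$ and an antisymmetric matrix $\sA$. When both variables lie in $D_a$, we first subtract the pole $1/(\zeta_a(z)-\zeta_a(w))$. For $z,w$ outside the discs, Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|\sA_{(a,k),(a',l)}|\le Ce^{-c(k+l)},\qquad |\mathsf f_{a,k}(z)|+|\mathsf b_{a,k}(w)|\le Ce^{-ck}.
\end{equation}

A half-differential without poles satisfies $r=\sA p$. Thus
\[
Z(V):=\det(1-\sR\sA)
\]
vanishes exactly when there is a non-zero holomorphic $V$-valued half-differential. Otherwise the Szeg\H o kernel of $V$ is $\sS=\sS^0+\mathsf f\,\sT\,\mathsf b$, with $\sT=(1-\sR\sA)^{-1}\sR$. Given covectors $\xi_i$ at \emph{sinks} $z_i$ and vectors $v_j$ at \emph{sources} $w_j$, the \emph{correlator} is
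\begin{equation}\label{eq:corr}
Z(V)\det\big[\xi_i\sS(z_i,w_j)v_j\big]
=\det\begin{pmatrix}\xi\sS^0v&\xi\mathsf f\\-\sR\mathsf bv&1-\sR\sA\end{pmatrix}.
\end{equation}
It is holomorphic in $V$. If a sink and a source coincide, we replace $\sS(z,z)$ by its regular part $\sS^{\rm reg}(z)$.

Let $B(z,w)$ be the Bergman bidifferential of $X$, normalized to have zero periods on the doubled cuts. The following facts are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:det}
\leavevmode
\begin{enumerate}
\item[(a)] Correlators are independent of the presentation, up to a constant factor and the multiplication of $V$ by a sign character. For the Fuchsian presentation, $Z(V)=\zeta(1/2,V)$.
\item[(b)] Let $J=v\otimes\xi$, and replace $V_a$ by $V_ae^{\epsilon J}$. The derivative of a correlator at $\epsilon=0$ is obtained by adding a source $v$ and a sink $\xi$ at a common point, and applying $\frac1{2\pi i}\oint$ over a circle around $D_a$.
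\item[(c)] Let $V=\chi$ be a line bundle, and let $c$ be a $1$-chain from the sources to the sinks that crosses each doubled cut $e$ algebraically $n_e$ times. The coefficient of $\prod\chi_e^{n_e}$ in the correlator is
\[
K(c)=\pm Z_0\exp\Big(\frac12\int_c\int_cB\Big),
\]
where $Z_0\ne0$ does not depend on $c$. The divergent self-interactions of the endpoints are removed in local coordinates. The formula also holds for an endpoint of multiplicity $k$, at which the derivatives of orders $0,\dots,k-1$ are inserted. In particular, $K(c)\neq0$.
\end{enumerate}
\end{lemma}

\subsection{The generating function}

Take $V=\rho\otimes\chi$. Let $\Theta$ be the coefficient of $\prod\chi_e^{m_e}$ in $Z(V)$ if there are no marked points, and in $Z(V)\det(\sS(y,x)v_x,v_y)$ otherwise. This is an invariant function.

For diagonal $\rho$, the correlator is a product of two correlators of rank one, which we call the two \emph{colours}. If $v_x=v_+$ and $v_y=v_-$, both marked points have the first colour. Hence $\ct_u\Theta=K(c_u)K(0)\ne0$, and we may define
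\begin{equation}\label{eq:Phi}
\Phi=\frac{\Theta}{K(c_u)K(0)}.
\end{equation}
By Lemma~\ref{lem:det}(a), $\Phi$ does not depend on the presentation. For $u=0$, it is the right-hand side of~\eqref{eq:main}.

\begin{lemma}\label{lem:modes}
We have $\Theta=\sum_d\Theta_d$, where $\Theta_d$ is an invariant polynomial of degree at most $d_e$ in $\rho_e$, and
\[
\|\Theta_d\|\le Ce^{-c|d|^2}\prod_eq_e^{(m_e^2+d_e^2)/4}.
\]
The constants depend only on the number of discs, the constants in~\eqref{eq:cauchy} and a bound for $\sS^0(y,x)$.
\end{lemma}

\begin{proof}
Expand~\eqref{eq:corr} by the Cauchy--Binet formula. Each term is a minor of $\sR$ times a minor of the matrix with blocks $\xi\sS^0v$, $\xi\mathsf f$, $\mathsf bv$ and $\sA$. The minor of $\sR$ selects $n_{a,k}\in\{0,1,2\}$ colours in each mode. For $e=\{a,\bar a\}$, define the energy
\[
E_e=\sum_k(k+\tfrac12)(n_{a,k}+n_{\bar a,k}),
\]
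and let $d_e$ be the number of singly occupied modes of $a$ and $\bar a$. The minor contains $q_e^{E_e}$, and it contains $\chi_e$ to the power $\sum_k(n_{a,k}-n_{\bar a,k})$. Since $\det\rho_e=1$, it has degree $d_e$ in $\rho_e$. Let $\Theta_d$ collect the terms of flux $m$ and degrees $d$. It is gauge invariant, because the determinant remains so when the blocks of $\sR$ are rescaled independently.

Give the first colour to the singly occupied modes of $a$, and the second to those of $\bar a$. The colours then have fluxes $(m_e\pm d_e)/2$. A colour with flux $n$ has energy at least $n^2/2$, so
\[
E_e\ge(m_e^2+d_e^2)/4 .
\]
The minors of total energy $E\geq1$ have size $O(\sqrt E)$, and there are $e^{O(\sqrt E)}$ of them. By~\eqref{eq:cauchy} and Hadamard's inequality, the second minor is at most $Ce^{-cE}$. Summing over $E$ gives the claim.
\end{proof}

By Lemmas~\ref{lem:expand} and~\ref{lem:modes}, $\Phi$ has a unique rapid expansion $\sum c_\Gamma W_\Gamma$. We define a signed measure on configurations by
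\[
\Pi(\alpha)=c_\Gamma\qquad\text{if $\alpha$ is an orientation of $\Gamma$.}
\]
It has total mass one by~\eqref{eq:ct}, and it is multiplicative over connected components. We write $\|\Pi\|$ for its total variation.

\begin{remark}
The expansion in Lemma~\ref{lem:modes} is the sewing sum for two free fermions. Their Fock space of charge $m$ is the product of a Heisenberg module with $\bigoplus_{k\equiv m\,(2)}\mathrm{Sym}^k\bC^2\otimes L(1,k^2/4)$, where $L(c,h)$ is the irreducible Virasoro module~\cite{Seg81}. Up to the Heisenberg factor, the Peter--Weyl components of $\Theta$ are therefore $c=1$ conformal blocks with a degenerate weight running through each cut. Their leading terms as $q\to0$ are built from the blocks of~\cite{LPR24}. We will not use this interpretation.
\end{remark}

\subsection{Degenerations}

The \emph{systole} of $\Sigma$ is the length of the shortest closed geodesic for the complete hyperbolic metric of its interior. A family of pairs $(\Sigma,u)$ is \emph{tame} if it contains finitely many topological types, the oscillation of $u$ is bounded, and the systole is bounded below.

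\begin{lemma}\label{lem:compact}
Every tame sequence has a subsequence with presentations of the following kind. The combinatorial type and the fluxes are fixed. The discs, coordinates and marked points converge, and remain disjoint in the limit. Each $q_e$ either equals one or tends to zero.
\end{lemma}

\begin{proof}
Add auxiliary boundary points to make the marked doubles stable, and pass to a limit in the Deligne--Mumford compactification. The vanishing cycles are permuted by the reflection of $X$. If one of them were isotopic to a closed curve in $\Sigma$, the systole would tend to zero. Hence they are all doubles of crosscuts. Now use real plumbing coordinates at the nodes~\cite{Liu02,HK14}, and cut the components of the limit into discs away from the nodes and marked points.
\end{proof}

We call the cuts with $q_e\to0$ \emph{necks}. Leaving them unglued gives the \emph{limit surface} $\Sigma_\infty$. A neck leaves two \emph{nodes} on $\partial\Sigma_\infty$, where the boundary values jump by $m_e$ and $-m_e$.

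\begin{proposition}\label{prop:bound}
The total variation $\|\Pi\|$ is bounded on every tame family. If all necks in Lemma~\ref{lem:compact} have zero flux, then $\Pi$ converges in total variation to the measure $\Pi$ of $\Sigma_\infty$, extended by zero to configurations that must cross a neck.
\end{proposition}

\begin{proof}
It suffices to consider a sequence as in Lemma~\ref{lem:compact}, for which the constants in Lemma~\ref{lem:modes} are uniform. Put $Q=\prod q_e^{m_e^2/2}$. A configuration crosses $e$ at least $|m_e|$ times, so only the $\Theta_d$ with $d_e\ge|m_e|$ for all $e$ contribute to it. Also $N_u(\Gamma)\le2^{|\Gamma|}$. Lemmas~\ref{lem:expand} and~\ref{lem:modes} give
\[
|K(c_u)K(0)|\,\|\Pi\|\le CQ\sum_d2^{|d|}(2+|d|)^{C(2+|d|)}e^{-c|d|^2}\le C'Q .
\]

Next, expand $K(c_u)$ in modes. On a neck, the least energy is $m_e^2/2$. It is attained only by filling the first $|m_e|$ modes on one side. These rows and columns insert a sink of multiplicity $|m_e|$ at one node and a source of the same multiplicity at the other. So $K(c_u)/Q$ converges to a rank one coefficient on $\Sigma_\infty$, which is non-zero by Lemma~\ref{lem:det}(c). The same holds for $K(0)$. This bounds $\|\Pi\|$.

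If the necks have zero flux, then setting their $q_e$ to zero gives the function $\Theta$ of $\Sigma_\infty$. Each $\Theta_d$ converges, and the sum over $d$ is dominated as above.
\end{proof}

\section{Level loops on a Riemann surface}\label{sec:loops}

Let $G(z,w)\sim-\log|z-w|$ be the Dirichlet Green's function of $\Sigma$, and let $h$ be the bounded harmonic extension of $u$. The GFF $\phi$ has mean $h$ and covariance $\pi^{-2}G$, so that the height gap is one. A random closed set $A$ is \emph{local} if, given $A$ and a harmonic function $h_A$, the field in $\Sigma\setminus A$ is a GFF with mean $h_A$~\cite{SS13}. We always view a subdomain as a surface by adding its prime ends.

\subsection{Local steps}

We use two known results for simply connected domains.

\begin{itemize}
\item[(P1)] \cite{SS13,WW17,PoW17} Let the boundary values be piecewise constant, at most $0$ on the left arc from $x$ to $y$ and at least $1$ on the right arc. There is a unique random curve from $x$ to $y$ which, at any stopping time, is local with boundary values $0$ on its left and $1$ on its right. This \emph{level line} is a function of the field. It is simple and meets the boundary only at $x$ and $y$. Raising the boundary values moves it to the left.

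\item[(P2)] \cite{SW12,ASW19,MW18} The zero-boundary field determines a $\CLE_4$, with independent uniform boundary values $\pm1$ inside its loops. Fix a half-disc $U$ at the boundary, and a slit in $U$ starting from the boundary. Follow the slit and trace each loop when it is first met. Stop at the end of the slit, or when a loop leaves $U$. Given the resulting hull $A$, an unfinished loop continues as an $\mathrm{SLE}_4$, and the unexplored loops outside it form a $\CLE_4$. Thus $A$ is local. The boundary values outside $A$ are zero, except that they are $\pm1$ on the inner side of an unfinished loop.
\end{itemize}

To transfer these results, let $D\subset\Sigma$ be simply connected and share boundary arcs with $\Sigma$. In $D$, write $\phi=\psi+H$. Here $\psi$ is a GFF in $D$ with piecewise constant boundary values equal to $u$ on the shared arcs, and $H$ is an independent harmonic function vanishing on those arcs. If $\kappa$ is a smooth cutoff vanishing near $\partial D\setminus\partial\Sigma$, integration by parts gives
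\begin{equation}\label{eq:CM}
\int|\nabla(\kappa H)|^2=\int|\nabla\kappa|^2H^2<\infty .
\end{equation}
By the Cameron--Martin theorem, $\phi$ and $\psi$ have equivalent laws on $\{\kappa=1\}$. A local set that is a function of $\psi$ and stays inside this region is therefore also defined for $\phi$. It is again local, with the same boundary values~\cite{SS13,ASW19}.

Up to adding an integer to $u$, we obtain two kinds of \emph{steps} in a half-disc $U$ whose closure lies in a boundary chart. If there are no marked points, an \emph{opening step} applies (P2). If there are marked points, with $x\in U$ and $y\notin\overline U$, a \emph{tracing step} follows the level line from $x$ until it leaves $U$. In both cases $\Sigma_A=\Sigma\setminus A$ has the topological type of $\Sigma$, and carries boundary data $u_A$ in the sense of Section~\ref{sec:det}.

\subsection{Closing a loop}

Suppose that $\Sigma$ is connected, is not a disc, and has marked points. Repeat tracing steps, always taking for $U$ the standard cusp neighbourhood of the current tip in the double punctured at the marked points. These steps cannot accumulate at an interior time of a simple curve that avoids the boundary. Indeed, the conformal types would then converge, while the traced pieces would become conformally small.

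\begin{lemma}\label{lem:close}
Almost surely, the tracing steps form a simple curve $\eta$ that converges to $y$.
\end{lemma}

\begin{proof}
By the Schwarz lemma, the surfaces met along the way form a tame family. We show that the probability of converging to $y$ is bounded below on this family. L\'evy's zero-one law then proves the lemma. It suffices to consider a sequence $\Sigma_k$ as in Lemma~\ref{lem:compact}. We may assume that $u$ jumps from $0$ to $1$ at $x$, and that $|u|\le M$.

\emph{Step 1: a route from $x$ to $y$.} Call a node or marked point of $\Sigma_\infty$ an entrance if the boundary values jump there from at most $0$ to at least $1$. Call it an exit in the opposite case. Every component has as many entrances as exits, and each neck with an exit at one node has an entrance at the other. Hence there is a chain of distinct components leading from $x$ to $y$ through such necks.

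In each of them, join the entrance to the exit by a thin tube containing neighbourhoods of both points. The tubes and the intervening necks form a simply connected domain $D_k\subset\Sigma_k$. Put the boundary values $0$ and $1$ on the left and right artificial sides of the tubes. Then (P1) applies to the field $\psi$ in $D_k$.

\emph{Step 2: the planar level line avoids the artificial sides.} Map $D_k$ onto an infinite strip with $x$ and $y$ at its ends. The artificial sides become boundedly many intervals of bounded length. By monotonicity, the level line of $\psi$ lies between the level lines for the left and right boundary values $(0,M)$ and $(-M,1)$. These two curves have translation invariant laws and avoid the boundary. So there is $\delta>0$, independent of $k$, such that the level line of $\psi$ stays at distance $2\delta$ from the artificial sides with probability at least $1/2$.

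\emph{Step 3: comparison.} Let $\kappa$ vanish within distance $\delta/2$ of the artificial sides and equal one beyond distance $\delta$. The support of $\nabla\kappa$ stays away from the necks, so the Green's functions converge near it. Hence $\EX H^2$ is bounded there, and~\eqref{eq:CM} has bounded expectation. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality, the event of Step 2 holds for $\psi+\kappa H$ with probability bounded below. On this event, uniqueness in (P1) shows that the tracing steps of $\phi$ follow the planar level line to $y$.
\end{proof}

By martingale convergence, $\eta$ is local, and the boundary data of $\Sigma\setminus\eta$ is locally constant.

\subsection{Explorations}

Start from locally constant boundary data. In one \emph{stage}, we choose a half-disc and a slit, depending measurably on the past, and make an opening step. If it leaves a loop unfinished, we complete that loop by Lemma~\ref{lem:close} and cut along it. We then discard all simply connected components.

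An \emph{exploration} is a sequence of stages, and $(\Sigma_n,u_n)$ denotes the state after $n$ stages. The loops traced are the \emph{level loops}. The field has consecutive integer boundary values on their two sides, and we orient them with the lower value on the left.

An exploration is \emph{complete} if, almost surely on the event that it finds finitely many non-contractible loops, the systole of $\Sigma_n$ tends to infinity.

\begin{lemma}\label{lem:complete}
Complete explorations exist.
\end{lemma}

\begin{proof}
Let $L_n=\sum e^{-2\ell(\gamma)}$, summed over the closed geodesics of $\Sigma_n$. This sum is finite. Removing a hull or cutting along a crosscut preserves the distinctness of the remaining conjugacy classes and increases their lengths. Hence $L_n$ decreases. At each stage, choose a half-disc and slit from a countable dense family, so that the expected decrease of $L_n$ is at least half its supremum over the family. These suprema tend to zero almost surely.

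Suppose that finitely many non-contractible loops are found and that the systole stays bounded. The sequence $(\Sigma_n,u_n)$ is then tame, and a limit surface has a component that is not a disc. In this component, fix a half-disc away from the nodes and a short slit. By (P2) and~\eqref{eq:CM}, the corresponding opening step in $\Sigma_n$ reaches the end of the slit with probability bounded below. Removing the slit lengthens a geodesic of bounded length by a definite amount, by the Schwarz lemma. So the suprema do not tend to zero, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:general}
Let $u$ be locally constant. Every complete exploration almost surely finds finitely many non-contractible loops. The configuration that they form has law $\Pi$.
\end{theorem}

\section{Martingale argument --- Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}

\subsection{One step}

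Fix a connected pair $(\Sigma,u)$ and a step in $U$ with hull $A$. A subscript $A$ denotes objects belonging to $(\Sigma_A,u_A)$. Choose a presentation with one piece, whose discs avoid the double of $\overline U$. Mapping out $A$ gives a presentation of $\Sigma_A$ with the same cuts and fluxes.

These presentations lie in a compact family, except that two newly created marked points may be close together. In that case we multiply the first row of~\eqref{eq:corr} by their distance. This leaves $\Phi_A$ unchanged, and makes the numerator and denominator of~\eqref{eq:Phi} extend continuously, with non-zero denominator, to coinciding points. Therefore the bounds of Lemma~\ref{lem:modes} hold for $\Phi_A$ uniformly in $A$.

Put $j=2\pi i\,\partial h$, and note that $B=-2\partial_z\partial_wG$. Both extend to $X$ by reflection. Moreover,
\[
j=\int_{c_u}B,
\]
because the two sides have the same poles and the same periods on the doubled cuts. For a real $1$-chain $c$ in $X$ avoiding the double of $\overline U$, define
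\[
M(c)=\exp\Big(\int_c\int_c(B_A-B)-\int_c(j_A-j)\Big).
\]
We claim that
\begin{equation}\label{eq:gauss}
\EX\,M(c)=1 .
\end{equation}
Indeed, $h_A-h$ and $G_A-G$ are harmonic outside $\overline U$ and vanish on $\partial\Sigma\setminus\overline U$. By Green's formula, there is a smooth complex function $f$, vanishing near $\overline U$, such that
\[
\int_c(j_A-j)=\pi(h_A-h,f),\qquad\int_c\int_c(B_A-B)=\tfrac12(G_A-G)(f,f).
\]
Computing $\EX\exp(-\pi(\phi-h,f))$ first directly, and then conditionally on $(A,h_A)$, gives~\eqref{eq:gauss}.

\begin{proposition}\label{prop:mart}
Put the vectors $v_+$ at $x$ and $v_-$ at $y$ whenever marked points are present. Then $\EX\,\Phi_A(\rho)=\Phi(\rho)$ for all $\rho$.
\end{proposition}

\begin{proof}
Let $J_\pm$ be the two elementary nilpotent matrices, and write
\[
\rho_e=\diag(t_e,t_e^{-1})\,e^{\nu_eJ_-}e^{\mu_eJ_+}.
\]
These coordinates cover a dense open set. By the uniform bounds, it suffices to compare the coefficients of each monomial in $t,\mu,\nu$.

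By Lemma~\ref{lem:det}(b), the coefficient of a monomial in $\mu,\nu$ is an integral, over concentric circles around the discs, of a correlator for a diagonal bundle. Each circle carries a source of one colour and a sink of the other. The marked points have the first colour. The correlator is thus a product of two correlators of rank one, and fixing the powers of $\chi$ and $t$ fixes the fluxes of both.

The integrand is therefore either zero or $\pm K(c_u-c)K(c)$, where $c$ is a chain with endpoints on the circles. We can choose $c$ to avoid the double of $\overline U$. By Lemma~\ref{lem:det}(c), the integrand for $\Phi$ is
\[
\pm\frac{K(c_u-c)K(c)}{K(c_u)K(0)}=\pm\exp\Big(\int_c\int_cB-\int_cj\Big).
\]
The integrand for $\Phi_A$ is this expression multiplied by $M(c)$. The signs agree, as one sees by shrinking $A$ continuously. Now apply~\eqref{eq:gauss}.
\end{proof}

A configuration of $(\Sigma_A,u_A)$ determines a configuration of $(\Sigma,u)$. After a tracing step, we prolong its arc by the traced curve. After an opening step, we join its arc, if any, to the unfinished loop, and delete the result if it is contractible.

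\begin{corollary}\label{cor:mart}
The image of $\Pi_A$ under this map has expectation $\Pi$.
\end{corollary}

\begin{proof}
An invariant function is determined by its values at $v_x=v_+$, $v_y=v_-$. For a tracing step, the claim therefore follows from Proposition~\ref{prop:mart} and the uniqueness of rapid expansions.

For an opening step, identify the two new marked points, when they exist, with fixed points $p,p'\in U\cap\partial\Sigma$, in this order. Write a multicurve with these marked points as $(\gamma,\Lambda)$, where $\gamma$ is an arc from $p$ to $p'$ and $\Lambda$ consists of loops. Let $a^\pm_{\gamma,\Lambda}$ be the expectation of its coefficient in $\Phi_A$ on the event that the unfinished loop has sign $\pm$. Let $a^0_\Lambda$ be the analogous expectation on the event that there is no unfinished loop.

For the sign $+$ the arc runs from $p$ to $p'$, and for the sign $-$ it runs backwards. Proposition~\ref{prop:mart} reads
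\[
\Phi=\sum_\Lambda a^0_\Lambda W_\Lambda+\sum_{\gamma,\Lambda}\big(a^+_{\gamma,\Lambda}\,\rho(\gamma)_{11}+a^-_{\gamma,\Lambda}\,\rho(\gamma)_{22}\big)W_\Lambda .
\]
Let $o$ be the trivial arc, for which $\rho(o)=1$. For $\gamma\ne o$, substitute $\rho(\gamma)_{22}=\tr\rho(\gamma)-\rho(\gamma)_{11}$. Both sides are then rapid expansions in the multicurves with marked points $p,p'$, evaluated at $(v_+,v_-)$. Uniqueness gives $a^+_{\gamma,\Lambda}=a^-_{\gamma,\Lambda}$ for $\gamma\neq o$, and
\begin{equation}\label{eq:open}
c_\Gamma=a^0_\Gamma+a^+_{o,\Gamma}+a^-_{o,\Gamma}+\sum a^-_{\gamma,\Lambda},
\end{equation}
where the sum is over the pairs $(\gamma,\Lambda)$ with $\gamma\ne o$ that close up to $\Gamma$.

Now fix a configuration with underlying multicurve $\Gamma$. For each pair in the last sum, its orientation selects exactly one of the two signs. Since $a^+=a^-$ for these pairs, its expected mass under the image of $\Pi_A$ is the right-hand side of~\eqref{eq:open}.
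\end{proof}

\begin{lemma}\label{lem:limit}
In Lemma~\ref{lem:close}, the measures $\Pi$ after successive tracing steps converge in total variation to the measure $\Pi$ of $\Sigma\setminus\eta$, with the arc $\eta$ added. Here all the measures are viewed on configurations of $\Sigma$.
\end{lemma}

\begin{proof}
On each small circle around $y$, take the two crosscuts that join $\partial\Sigma$ to the left and right sides of $\eta$. Both have zero flux. Once the rest of $\eta$ lies within distance $\epsilon$ of $y$, these crosscuts form two families of modulus at least $c\log(1/\epsilon)$. Between the two families lies a disc containing the tip and $y$. Away from this disc, the surfaces converge to $\Sigma\setminus\eta$ in the Carath\'eodory sense.

The limit surface is thus $\Sigma\setminus\eta$ together with a disc carrying the two marked points, and its necks have zero flux. The disc has only one configuration. Apply Proposition~\ref{prop:bound}.
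\end{proof}

\subsection{Proof of the theorems}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
After any step or stage, push the measure $\Pi$ of the current surface forward to configurations of $(\Sigma,u)$. To do so, add the finished loops, join the arc to the unfinished loop, and delete contractible loops. Let $P_n$ be the resulting signed measure after $n$ stages, so that $P_0=\Pi$.

\emph{Step 1: bounded martingales.} Fix a configuration $\alpha$ with $k$ loops. Its mass is zero once more than $k$ non-contractible loops have been finished. Until then, the current surfaces belong to one tame family. Indeed, their first Betti number does not increase, none of their components is a disc, their systole does not decrease, and the oscillation of their boundary data has grown by at most $k+1$. By Proposition~\ref{prop:bound}, the mass of $\alpha$ is uniformly bounded. Corollary~\ref{cor:mart} and Lemma~\ref{lem:limit} now show that $P_n(\alpha)$ is a bounded martingale.

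\emph{Step 2: bounded energy.} Let $\mathcal D_n$ be the Dirichlet energy of the harmonic extension of $u_n$. We claim that $\mathcal D_n$ is almost surely bounded on the event that finitely many non-contractible loops are found.

Fix $n_0$, and let $c=c_{u_{n_0}}$, which is a cycle in $\Sigma_{n_0}$. As long as all further finished loops are contractible, the homology class of $c$ is defined in the current surface. At each step it can be represented outside $\overline U$. The periods of $j_A-j$ and $B_A-B$ on such cycles are real. By~\eqref{eq:gauss}, the product of the factors $M(c/2)$ over successive steps is thus a positive martingale. The periods are continuous when a contractible loop closes. By Fatou's lemma, the product remains a supermartingale across stages, if we stop it when a non-contractible loop is finished.

At the end of a stage there are no marked points, so $j=\int_cB$ and $\int_cj=-\pi\mathcal D_n$. The product then equals $\exp(\pi(\mathcal D_n-\mathcal D_{n_0})/4)$. A positive supermartingale is almost surely bounded, and $n_0$ is arbitrary. This proves the claim.

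\emph{Step 3: the limit.} If infinitely many non-contractible loops are found, then $P_n(\alpha)\to0$. Otherwise, the sequence $(\Sigma_n,u_n)$ is tame. By completeness, every subsequential limit surface is a union of discs. A neck with non-zero flux would force $\mathcal D_n\to\infty$, so by Step 2 there is none. By Proposition~\ref{prop:bound}, the measure $\Pi$ of $\Sigma_n$ concentrates on the empty configuration. Hence $P_n$ converges to the unit mass at the configuration found. By bounded convergence,
\[
\Pi(\alpha)=\PR[\text{finitely many non-contractible loops are found, and they form }\alpha].
\]
The left-hand side sums to one over $\alpha$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $u=0$. Theorem~\ref{thm:general} gives $\PR[\mathbf\Gamma=\Gamma]=N(\Gamma)c_\Gamma$. To deduce~\eqref{eq:main}, it remains to show that $c_\Gamma=0$ whenever $N(\Gamma)=0$.

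Multiplying $\rho$ by a sign character leaves $\Phi$ unchanged, because the character can be absorbed into $\chi$. By uniqueness of the expansion, $c_\Gamma\ne0$ implies that $\Gamma$ meets every crosscut an even number of times. Its complementary regions can then be labelled alternately $0$ and $1$, with $0$ along $\partial\Sigma$. So $N(\Gamma)\ge1$.
\end{proof}

Lemmas~\ref{lem:expand} and~\ref{lem:modes} also give the tail bound $\PR[|\mathbf\Gamma|\ge k]\le Ce^{-ck^2}$.

\begin{example}\label{ex:annulus}
Let $\Sigma$ be an annulus with core geodesic of length $\ell$, and let $\rho$ have eigenvalues $t^{\pm1}$. By Jacobi's triple product, the right-hand side of~\eqref{eq:main} is $\sum_{n\in\bZ}e^{-n^2\ell}t^{2n}$. Taking $t=i$ gives
\[
\PR[\mathbf\Gamma=\emptyset]=\sum_{n\in\bZ}(-1)^ne^{-n^2\ell}.
\]
This agrees with the Brownian bridge description of two-valued sets in~\cite{ALS20,ALS22}.
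\end{example}

\begin{example}\label{ex:torus}
Let $\Sigma$ be a one-holed torus with generators $\gamma_1,\gamma_2$ and commutator $\gamma_0$. Let the lengths of the generators tend to infinity while they cross at a fixed angle. Choose the lift so that $\gamma_1$, $\gamma_2$ and $\gamma_1\gamma_2^{\pm1}$ have positive trace; the trace of $\gamma_0$ is negative. Write $w(\gamma)=e^{-\ell(\gamma)/2}$ and $w=w(\gamma_1)w(\gamma_2)$.

The leading contribution to the coefficient of $\tr\rho(\gamma_0)$ comes from the terms of~\eqref{eq:selberg} that use each of $\gamma_1^{\pm1},\gamma_2^{\pm1}$ once. Reducing them with the Fricke trace identity gives
\[
2w(\gamma_0)+2w\big(w(\gamma_1\gamma_2)+w(\gamma_1\gamma_2^{-1})\big)-2w^2\;\sim\;4w(\gamma_0)-2w^2 .
\]
Since $N(\{\gamma_0\})=2$, the probability that a single loop cuts off the handle, with no other non-contractible loop, satisfies
\[
\PR[\mathbf\Gamma=\{\gamma_0\}]\sim8e^{-\ell(\gamma_0)/2}-4e^{-\ell(\gamma_1)-\ell(\gamma_2)} .
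\]
This loop is null-homologous, so abelian connections cannot detect it.
\end{example}

\appendix

\section{Properties of the determinant}\label{app}

We prove Lemma~\ref{lem:det}. Since correlators are holomorphic in $V$, we may assume that $Z(V)\ne0$. This holds generically, because a generic twist of a spin bundle has no holomorphic section.

\smallskip

\emph{Proof of} (b). Let $J_a$ act as $J$ on the modes of $D_a$ and as zero on the other modes. By~\eqref{eq:R}, $\delta\sR=\sR J_a-J_a\sR$. Hence
\[
\delta\sT=\sT J_a(1+\sA\sT)-(1+\sT\sA)J_a\sT,\qquad\delta\log Z=\tr J_a(\sT\sA-\sA\sT).
\]
The regular and polar Laurent coefficients of $\sS(\cdot,w)$ are $(1+\sA\sT)\mathsf b(w)$ and $\sT\mathsf b(w)$. Those of $\sS(z,\cdot)$ are $\mathsf f(z)(1+\sT\sA)$ and $-\mathsf f(z)\sT$. Also $\sS^{\rm reg}(z)=\mathsf f(z)\sT\mathsf b(z)$. Integrating over a circle around $D_a$, we obtain
\begin{equation}\label{eq:var}
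\delta\sS(z,w)=-\frac1{2\pi i}\oint\sS(z,\cdot)\,J\,\sS(\cdot,w),\qquad
\delta\log Z=\frac1{2\pi i}\oint\tr\big(J\sS^{\rm reg}\big).
\end{equation}
The formula for a determinant bordered by one row and one column now gives~(b).

\smallskip

\emph{Proof of} (a). The doubles of crosscuts span a Lagrangian subspace of $H_1(X;\bZ/2)$, which is already spanned by the doubled cuts of any presentation. The quadratic form of our spin structure vanishes on this subspace, since the doubled cuts bound discs in the pieces. Two such spin structures therefore differ by a sign character of $\pi_1(\Sigma)$.

For a given spin structure, $\sS$ is intrinsic, and $\sS^{\rm reg}$ is a holomorphic one-form with values in $\operatorname{End}V$. The second formula in~\eqref{eq:var} pairs the class of the deformation in $H^1(\Sigma;\operatorname{End}V)$ with the periods of $\sS^{\rm reg}$ on doubled crosscuts. This pairing does not refer to the presentation, so $Z$ is determined up to a constant.

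In the Fuchsian presentation, the coordinates $\zeta_a$ are M\"obius maps. The transpose of $\sR\sA$ is then the transfer operator of the Schottky group on half-differentials, with matrix weights $V$. The holomorphic fixed point formula gives
\[
\tr(\sR\sA)^n=\sum_\gamma\sgn(\tr\gamma)\,\tr V(\gamma)\,\frac{e^{-\ell(\gamma)/2}}{1-e^{-\ell(\gamma)}},
\]
summed over the cyclically reduced words of length $n$. Replace the exponent $1/2$ of the derivatives in the transfer operator by $s$, keeping their signs. This gives an entire family of trace class operators. As in~\cite{GLZ04}, its determinant equals~\eqref{eq:selberg} for large $\operatorname{Re}s$. Thus $Z(V)=\zeta(1/2,V)$.

\smallskip

\emph{Proof of} (c). We may take $\Sigma$ connected and use a presentation with one piece. Let the doubled cuts be the $A$-cycles of $X$. Write $\omega$ for the normalized holomorphic differentials, $\tau$ for the period matrix, $\theta$ for the theta function and $E$ for the prime form. Let $\lambda$ be the point of the Jacobian given by $\chi$ and the spin structure. By~\cite[Ch.~II]{Fay73},
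\[
\sS(z,w)=\frac{\theta(\lambda+\int_w^z\omega)}{\theta(\lambda)E(z,w)},\qquad\sS^{\rm reg}=\sum_k\omega_k\,\partial_k\log\theta(\lambda).
\]
By~\eqref{eq:var}, it follows that $Z(\chi)=Z_0\theta(\lambda)$ with $Z_0\ne0$. Fay's identity turns the correlator into
\[
\pm Z_0\,\theta\Big(\lambda+\sum_i\int_{w_i}^{z_i}\omega\Big)\frac{\prod_{i<j}E(z_i,z_j)E(w_i,w_j)}{\prod_{i,j}E(z_i,w_j)}.
\]
Take one term of the theta series. Since $B=d_zd_w\log E$, and the periods of $B$ along the $B$-cycles are $2\pi i\omega$, this term is the expression $K(c)$. To obtain endpoints of higher multiplicity, divide by the Vandermonde determinants of the merging points and pass to the limit.\qed

\end{document}
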